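# One quantum message can be exponentially stronger than classical interaction for total functions

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $\varepsilon>0$ we construct an explicit total Boolean function on $n$-bit inputs that can be computed with a single message of $O(\log n)$ qubits, without prior entanglement, while every randomized protocol, with any number of rounds, needs $\Omega(n^{1/2-\varepsilon})$ bits. With $O(\log^2 n)$ qubits the classical bound becomes $\Omega(\sqrt n)$. The largest previously known advantage of one-way quantum communication for a total function was quadratic, and it held only against one-way classical protocols.

We also give a total function with randomized one-way complexity $\Omega(\sqrt n)$ that has a classical simultaneous-message protocol using $O(\log n)$ bits and $O(\log n)$ EPR pairs.

## 1. Introduction

Let $\mathsf Q^{\to}(f)$ be the number of qubits that Alice must send to Bob, in one message and without prior entanglement, so that he can compute $f(x,y)$. Let $\mathsf R^{\to}(f)$ and $\mathsf R(f)$ be the public-coin randomized complexities with one message and with unrestricted interaction. The allowed error is $1/3$ on every input. Logarithms are binary.

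For partial functions, exponential quantum advantages are well known. Raz [Raz] gave one for interactive protocols. Gavinsky, Kempe, Kerenidis, Raz and de Wolf [GKKRW] separated $\mathsf Q^\to$ from $\mathsf R^\to$, and Klartag and Regev [KR] separated $\mathsf Q^\to$ from $\mathsf R$.

For total functions, even a superlinear gap between $\mathsf Q^\to$ and $\mathsf R^\to$ was a long-standing problem [ALRT]. The best previous results are from 2026.

* **One quantum message.** Gavinsky [Gav26b] gave a total function with $\mathsf Q^\to=O(\sqrt n)$ and $\mathsf R^\to=\Omega(n)$. It also has simultaneous-message protocols of cost $O(\sqrt n)$, either with quantum messages or with classical messages and $O(\sqrt n)$ EPR pairs. Its interactive classical complexity is only $\Theta(\sqrt n)$.
* **Two or more quantum messages.** Gavinsky [Gav26a] gave a total function with a two-message quantum protocol of polylogarithmic cost and $\mathsf R=\widetilde\Omega(n^{1/6})$. Le Gall [LG] improved the bound to $\widetilde\Omega(\sqrt n)$, and to $\Omega(n^{1-\varepsilon})$ with more quantum messages. Hasegawa and Le Gall [HL] obtained a polynomial gap with constantly many messages.
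* **Much prior entanglement.** Anselm, Kundu, Lalonde and Nayak [AKLN] gave a total function computable with $O(\log n)$ bits of one-way communication and $\Theta(n)$ EPR pairs. For that function both $\mathsf Q^\to$ and $\mathsf R^\to$ are $\Theta(n^{1/3})$.

Whether one quantum message can give an exponential advantage for a total function is posed as an open problem in [ADGG]; see also [HL, AKLN]. We show that it can, even against interactive classical protocols.

**Theorem 1.** For every sufficiently large $n$ and every prime $M\le n^{1/4}$, there is an explicit total function $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ with
$$
\mathsf Q^\to(f)=O\!\left(\frac{\log^2 n}{\log M}\right),\qquad \mathsf R(f)=\Omega\!\left(\frac{\sqrt n}{M}\right).
$$
The implied constants are absolute. In particular, there are total functions with

* $\mathsf Q^\to=O(\log n)$ and $\mathsf R=\Omega(n^{1/2-\varepsilon})$, for any fixed $\varepsilon\in(0,1/4]$ (take $M=\Theta(n^{\varepsilon})$);
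* $\mathsf Q^\to=O(\log^2 n)$ and $\mathsf R=\Omega(\sqrt n)$ (take $M=2$).

**Theorem 2.** For every sufficiently large $n$, there is an explicit total function $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ with $\mathsf R^\to(f)=\Omega(\sqrt n)$ that has both of the following protocols:

* a one-way protocol using $O(\log n)$ qubits;
* a protocol in which Alice and Bob share $O(\log n)$ EPR pairs and each sends $O(\log n)$ classical bits to a referee.

Both protocols accept every 1-input with certainty.

Here "explicit" means computable in time polynomial in $n$. Since $\mathsf R^\to(f)\le 2^{O(\mathsf Q^\to(f))}$ always holds [Kre], the relation $\mathsf R=2^{\Omega(\mathsf Q^\to)}$ in Theorem 1 is optimal up to the constant in the exponent.

### Ideas and their sources

Alice holds a pair $F$ of homogeneous polynomials in two variables. Bob holds another pair $G$, a $2\times2$ matrix $T$ of polynomials, and a linear map $\gamma$ of the plane. They must decide whether $T^{-1}(F-G)$ is invariant under $\gamma$.

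Alice sends the superposition of all pairs $(z,F(z))$, and Bob tests its symmetry. A polynomial identity that fails somewhere fails almost everywhere, so no promise is needed.

The same algebraic structure might also help a classical protocol, and the main task is to show that it does not. A random $T$ makes information about $F$ useless unless it concerns the values of $F$ at points in a common orbit of $\gamma$. A random $\gamma$ then prevents Alice from knowing which points these are. To defeat interaction, we give Bob many candidate inputs and ask whether any of them fits $F$.

The construction builds on several earlier ideas.

* The quantum test combines fingerprinting [BCWW] with hidden matchings [BJK, GKKRW]. Related invariance problems appear in [Mon, AKLN, Gav26b].
* Reusing one state for many tests appears in [Gav16, HLM]. Hiding the relevant instance among many is familiar from round elimination [MNSW].
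* As in [KR], the classical bound comes from a theorem saying that random subspaces sample large sets. Our proof of that theorem adapts the density-restoring partitions of [GLMWZ, GPW] to divisibility of polynomials. Like [Gav26b, AKLN], it then estimates a high moment.

Apart from textbook facts, we use Linnik's theorem and two standard results on expanders. They are stated where needed.

## 2. The basic function

### Parameters

Fix a large $n$ and a prime $M\le n^{1/4}$. By Linnik's theorem [Lin], the least prime congruent to $1$ modulo $M$ is at most $M^{O(1)}$. Let $q$ be the least power of this prime that is at least $n^4$. Then
$$M\mid q-1,\qquad n^4\le q\le n^{O(1)}.$$
Let $\mathbb F=\mathbb F_q$ and fix $\omega\in\mathbb F$ of multiplicative order $M$. Put
$$
e=\left\lfloor\frac{n}{100M\log q}\right\rfloor,\qquad D=Me,\qquad N=2D,\qquad t=\left\lfloor\sqrt{\frac{e\log q}{2M}}\right\rfloor .
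$$
For large $n$ we have $e\ge1$, $N\le n$, $t\ge2$ and $t=\Theta(\sqrt n/M)$.

### Forms

A *form* is a homogeneous polynomial in $\mathbb F[X,Y]$. Let $P_d$ be the $(d+1)$-dimensional space of forms of degree $d$, including $0$. Let $E_d=P_d^2$, whose elements we treat as column vectors. A form divides a vector if it divides both entries.

A nonzero form of degree $d$ has at most $d$ roots on the projective line over the algebraic closure $\overline{\mathbb F}$. Two nonzero forms are coprime exactly when they have no common root. Greatest common divisors and least common multiples are taken up to scalars.

We repeatedly use the Schwartz–Zippel lemma: a nonzero polynomial of degree $a$ over $\overline{\mathbb F}$ vanishes at a uniform point of $\mathbb F^m$ with probability at most $a/q$.

For $L\in\mathrm{GL}_2(\mathbb F)$, view the rows of $L$ as linear forms $\ell_1,\ell_2$, and define
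$$
\gamma=\gamma_L=L^{-1}\begin{pmatrix}\omega&0\\0&1\end{pmatrix}L .
$$
This map has order $M$, and it satisfies $\ell_1\circ\gamma=\omega\ell_1$ and $\ell_2\circ\gamma=\ell_2$. For $p\in P_d$ put
$$p^L=p(\ell_1^M,\ell_2^M)\in P_{Md},$$
and use the same notation entrywise for vectors. The map $p\mapsto p^L$ is linear, injective and multiplicative. Expanding in the basis $\ell_1^i\ell_2^{Md-i}$ shows:

> **(Inv)** The $\gamma_L$-invariant elements of $P_{Md}$ are exactly the forms $p^L$ with $p\in P_d$.

### Twisted Symmetry

Alice receives $F\in E_N$. Bob receives
$$b=(L,T,G)\in\mathcal B:=\mathbb F^{2\times2}\times P_D^{2\times2}\times E_N .$$
Call $b$ *regular* if $L$ is invertible and $\det T$ is not the zero polynomial. For regular $b$, let
$$H=T^{-1}(F-G)\in\mathbb F(X,Y)^2 .$$
Define
$$
\mathrm{TS}(F,b)=1\quad\Longleftrightarrow\quad b\text{ is regular and }H\circ\gamma_L=H .
$$

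This is a total function. Alice's input consists of $4D+2$ field elements and Bob's of $8D+10$, so each fits in $n/2$ bits. To get a function on $\{0,1\}^n\times\{0,1\}^n$, compose with efficiently computable surjections from $\{0,1\}^n$ onto the two input sets. This changes no communication complexity.

For regular $b$, define the affine subspace
$$V_b=\{G+Tp^L:\ p\in E_e\}\subseteq E_N .$$

**Lemma 3.** If $b$ is regular and $F\in V_b$, then $\mathrm{TS}(F,b)=1$. For every $b$, at most a $1/q$ fraction of all $F$ satisfy $\mathrm{TS}(F,b)=1$.

*Proof.* If $F=G+Tp^L$, then $H=p^L$ is invariant. For the second claim we may assume $b$ is regular. The set of $F$ with $\mathrm{TS}(F,b)=1$ is then an affine subspace of $E_N$. It is proper, because it does not contain $G+T(\ell_1\ell_2^{D-1},0)^{\mathsf T}$. ∎

## 3. The quantum test

Alice's basic message is the $O(\log n)$-qubit state
$$
|\psi_F\rangle=\frac1q\sum_{z\in\mathbb F^2}|z,F(z)\rangle .
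$$

**Lemma 4.** For every $b$ there is an orthogonal projector $\Pi_b$ such that, for every $F$:

* if $\mathrm{TS}(F,b)=1$, then $\Pi_b|\psi_F\rangle=|\psi_F\rangle$;
* if $\mathrm{TS}(F,b)=0$, then $\langle\psi_F|\Pi_b|\psi_F\rangle\le M^{-1/2}$.

*Proof.* If $b$ is not regular, take $\Pi_b=0$. Otherwise let $\Delta=\det T$, a nonzero form of degree $N$. Call $z\in\mathbb F^2$ *good* if $\Delta(\gamma^jz)\ne0$ for all $j$, and *bad* otherwise. The good points form a $\gamma$-invariant set, and the fraction of bad points is at most $MN/q$.

Define a permutation $U$ of the basis states $|z,v\rangle$, $z,v\in\mathbb F^2$. It is the identity when $z$ is bad. When $z$ is good, it acts by
$$
U\,|z,\;G(z)+T(z)h\rangle=|\gamma z,\;G(\gamma z)+T(\gamma z)h\rangle\qquad(h\in\mathbb F^2).\tag{1}
$$
This is well defined because $T(z)$ is invertible. Since $U^M=I$, the operator
$$\Pi_b=\frac1M\sum_{j=0}^{M-1}U^j$$
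is an orthogonal projector. For good $z$ we have $F(z)=G(z)+T(z)H(z)$, so
$$
\langle\psi_F|U^j|\psi_F\rangle=\Pr_z\big[z\text{ is bad, or }z\text{ is good and }H(\gamma^jz)=H(z)\big].
$$
If $\mathrm{TS}(F,b)=1$, this equals $1$ for every $j$, which proves the first claim.

Suppose $\mathrm{TS}(F,b)=0$ and $1\le j<M$. Since $M$ is prime, $\gamma^j$ generates the same group as $\gamma$, so $H\circ\gamma^j\neq H$. Write $H=J/\Delta$, where $J=\operatorname{adj}(T)(F-G)\in E_{3D}$. Then $(J\circ\gamma^j)\Delta-J\,(\Delta\circ\gamma^j)$ is a nonzero element of $E_{5D}$. By Schwartz–Zippel,
$$
\langle\psi_F|U^j|\psi_F\rangle\le\frac{MN+5D}{q}\le\frac1{3M}.\tag{2}
$$
Hence $\langle\psi_F|\Pi_b|\psi_F\rangle\le\frac4{3M}\le M^{-1/2}$. ∎

## 4. The sampling theorem

For a nonempty set $A\subseteq E_N$, write $\mu(A)=|A|/|E_N|$. Define
$$
\rho_A(b)=\frac1{\mu(A)}\cdot\frac{|A\cap V_b|}{|V_b|}
$$
for regular $b$, and $\rho_A(b)=0$ otherwise. Both classical lower bounds follow from the next theorem.

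**Theorem 5.** If $\mu(A)\ge2^{1-t}$, then
$$\mathop{\mathbb E}_{b\in\mathcal B}\ \min\{1,\rho_A(b)\}\ \ge\ \kappa:=\frac1{200}.$$

Expectations are uniform unless stated otherwise. Throughout this section put
$$\theta=q^{1/(2M)},\qquad k=\frac{2Mt}{\log q}.$$
The number $k$ need not be an integer. By the choice of $t$,
$$\theta^k=2^t,\qquad tk\le e.\tag{3}$$

### 4.1 Spread functions

For a nonzero form $m$ of degree at most $d$, let $E_d[m]=mE_{d-\deg m}$ be the space of multiples of $m$ in $E_d$. It has codimension $2\deg m$. For $\phi:E_d\to\mathbb R$, define
$$\phi_m(u)=\mathop{\mathbb E}_{v\in E_d[m]}\phi(u+v).$$

Suppose $\deg\operatorname{lcm}(a,a')\le d$. Then $E_d[a]\cap E_d[a']=E_d[\operatorname{lcm}(a,a')]$, and counting dimensions gives $E_d[a]+E_d[a']=E_d[\gcd(a,a')]$. Therefore
$$(\phi_a)_{a'}=\phi_{\gcd(a,a')}.\tag{4}$$

The *normalized indicator* of a nonempty set is its indicator function divided by its density. A nonnegative function $\phi$ on $E_d$ with mean $1$ is *spread* if, pointwise,
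$$\phi\le2^t\qquad\text{and}\qquad\phi_m\le\theta^{\deg m}\ \text{ for every nonzero form }m\text{ of degree at most }d.$$

A *piece* is a set $F_0+sA'\subseteq E_N$, where $F_0\in E_N$, $s$ is a nonzero form of degree at most $k$, and $A'\subseteq E_{N-\deg s}$ has a spread normalized indicator.

**Lemma 6.** If $\mu(A)\ge2^{1-t}$, then $A$ contains disjoint pieces that together cover at least half of $A$.

*Proof.* It suffices to find a piece inside any set $B$ with $\mu(B)\ge2^{-t}$. We can then remove pieces from $A$ until less than half of $A$ remains.

Consider all cosets $C=F_0+E_N[s]$, for all nonzero forms $s$ of degree at most $N$. Choose one maximizing $\theta^{-\deg s}\,|B\cap C|/|C|$, and put $\alpha=|B\cap C|/|C|$. Comparison with $s=1$ gives $\alpha\ge2^{-t}\theta^{\deg s}$. Since $\alpha\le1$, (3) gives $\deg s\le k$. Also $\alpha\ge2^{-t}$.

Write $B\cap C=F_0+sA'$, so that $A'$ has density $\alpha$ in $E_{N-\deg s}$. The map $u\mapsto F_0+su$ takes each coset of $E_{N-\deg s}[m]$ onto a coset of $E_N[sm]$. By maximality, $A'$ has density at most $\alpha\theta^{\deg m}$ in each such coset. So its normalized indicator is spread. ∎

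**Lemma 7.** Let $\phi$ be spread on $E_d$, where $d\ge tMk$. Let $r\le t$, and let $w_1,\dots,w_r$ be pairwise coprime nonzero forms of degree at most $(M-1)k$. Then for any nonzero forms $m_1,\dots,m_r$ with $\deg(w_im_i)\le d$,
$$
\mathop{\mathbb E}_{u\in E_d}\ \prod_{i=1}^r\phi_{w_im_i}(u)\le\prod_{i=1}^r\theta^{\deg m_i}.
$$

*Proof.* If $\deg m_i>k$, then $\phi_{w_im_i}\le2^t\le\theta^{\deg m_i}$ pointwise, and that factor can be removed from both sides. So assume that every $m_i$ has degree at most $k$.

Put $a_i=w_im_i$ and $\Lambda_i=\operatorname{lcm}(a_1,\dots,a_i)$, with $\Lambda_0=1$. Every $\Lambda_i$ has degree at most $tMk\le d$. The product $\prod_{j<i}\phi_{a_j}$ is invariant under translation by $E_d[\Lambda_{i-1}]$. Hence, by (4) and spreadness,
$$
\mathbb E\prod_{j\le i}\phi_{a_j}
=\mathbb E\Big[\phi_{\gcd(a_i,\Lambda_{i-1})}\prod_{j<i}\phi_{a_j}\Big]
\le\theta^{\deg\gcd(a_i,\Lambda_{i-1})}\ \mathbb E\prod_{j<i}\phi_{a_j}.
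$$
Since $\deg\gcd(a_i,\Lambda_{i-1})=\deg a_i+\deg\Lambda_{i-1}-\deg\Lambda_i$, the exponents sum to $\sum_i\deg a_i-\deg\Lambda_r$. The $w_i$ are pairwise coprime, so their product divides $\Lambda_r$. The sum is therefore at most $\sum_i\deg m_i$. ∎

### 4.2 Averaging over the matrix $T$

Fix a piece $A_0=F_0+sA'$, and let $\phi$ be the normalized indicator of $A'$. Put
$$\sigma=\deg s,\qquad d=N-\sigma,\qquad e'=e-\sigma .$$
By (3) and $t\ge2$, we have $\sigma\le k\le e/2$. Thus $e'\ge k$ and $d\ge D\ge tMk$.

For $L\in\mathrm{GL}_2(\mathbb F)$ and $u\in E_d$, define
$$
w_L=\prod_{j=1}^{M-1}s\circ\gamma_L^j,\qquad
Z_L(u)=\mathop{\mathbb E}_{T\in P_D^{2\times2}}\ \mathop{\mathbb E}_{p\in E_{e'}}\ \phi\big(u+w_LTp^L\big).
$$
The degrees match, since $(M-1)\sigma+D+Me'=d$. We will see in §4.4 that $Z_L$ controls $\rho_{A_0}$.

**Lemma 8.** Let $p=(p_1,p_2)^{\mathsf T}\in E_{e'}$ be nonzero, and let $g=\gcd(p_1,p_2)$. For uniform $T$, the vector $w_LTp^L$ is uniform in $E_d[w_Lg^L]$.

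*Proof.* Put $a_i=(p_i/g)^L$, a form of degree $r=M(e'-\deg g)\le D$. A common root $z$ of $a_1,a_2$ would give the common root $(\ell_1(z)^M,\ell_2(z)^M)$ of $p_1/g$ and $p_2/g$. So $a_1,a_2$ have no common root.

We claim that the linear map
$$P_D^2\to P_{D+r},\qquad(x,y)\mapsto xa_1+ya_2$$
is surjective. This is clear if $r=0$. Otherwise $a_1,a_2$ are nonzero and coprime, so the kernel is $\{(ha_2,-ha_1):h\in P_{D-r}\}$. The image then has dimension $2(D+1)-(D-r+1)=D+r+1$, as claimed.

Applying this to the two independent rows of $T$ shows that $T(a_1,a_2)^{\mathsf T}$ is uniform in $E_{D+r}$. Multiplying by $w_Lg^L$ proves the lemma. ∎

**Lemma 9.** If $w_{L_1},\dots,w_{L_t}$ are pairwise coprime, then
$$
\frac1t\sum_{i=1}^t\ \mathop{\mathbb E}_{u\in A'}\ \frac1{1+Z_{L_i}(u)}\ \ge\ \frac16 .
$$

*Proof.* By Lemma 8, $Z_L=\mathbb E_p\,\xi_{L,p}$, where $\xi_{L,0}=\phi$ and $\xi_{L,p}=\phi_{w_Lg^L}$ for a nonzero $p$ whose entries have gcd $g$. Define weights
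$$\tau(0)=2^t,\qquad\tau(p)=\theta^{\deg g^L}=q^{(\deg g)/2}\quad(p\ne0).$$
Take any $I\subseteq\{1,\dots,t\}$ and any vectors $p^{(i)}\in E_{e'}$. Bound the factors with $p^{(i)}=0$ by $2^t$, and apply Lemma 7 to the others. This gives
$$
\mathop{\mathbb E}_{u\in E_d}\prod_{i\in I}\xi_{L_i,p^{(i)}}(u)\le\prod_{i\in I}\tau(p^{(i)}).\tag{5}
$$

Up to scalars there are at most $2q^j$ nonzero forms of degree $j$. For $j\le e'$, each of them divides a uniform $p\in E_{e'}$ with probability $q^{-2j}$. Also $2^t=q^{k/(2M)}\le q^{e'}$. Therefore
$$
\mathop{\mathbb E}_p\tau(p)\le1+\sum_{j\ge1}2q^j\cdot q^{-2j}\cdot q^{j/2}+2^tq^{-2(e'+1)}\le2 .
$$
Averaging (5) over independent $p^{(i)}$ gives $\mathbb E_{u\in E_d}\prod_{i\in I}Z_{L_i}(u)\le2^{|I|}$. Now sum over $I$ and use $\phi\le2^t$:
$$
\mathop{\mathbb E}_{u\in A'}\prod_{i=1}^t\big(1+Z_{L_i}(u)\big)\le2^t\mathop{\mathbb E}_{u\in E_d}\prod_{i=1}^t\big(1+Z_{L_i}(u)\big)\le2^t\cdot3^t .
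$$
Finally, the AM–GM inequality and the convexity of $x\mapsto x^{-1/t}$ give
$$
\mathop{\mathbb E}_{u\in A'}\frac1t\sum_i\frac1{1+Z_{L_i}(u)}\ \ge\ \mathop{\mathbb E}_{u\in A'}\Big(\prod_i\big(1+Z_{L_i}(u)\big)\Big)^{-1/t}\ \ge\ \frac16 .\qquad∎
$$

### 4.3 Averaging over $L$

Call $L\in\mathrm{GL}_2(\mathbb F)$ *separating* if $w_L$ is coprime to $s$. Equivalently, the forms $s\circ\gamma_L^j$ for $0\le j<M$ are pairwise coprime.

**Lemma 10.**
$$
\mathop{\mathbb E}_{L\in\mathrm{GL}_2(\mathbb F)}\Big[\mathbf 1[L\text{ is separating}]\ \mathop{\mathbb E}_{u\in A'}\frac1{1+Z_L(u)}\Big]\ \ge\ \frac1{12}.
$$

*Proof.* Fix nonzero $\alpha,\beta\in\overline{\mathbb F}^{\,2}$ and $1\le j<M$. The vector $\gamma_L^j\beta$ is proportional to $\alpha$ exactly when
$$\omega^j\ell_1(\beta)\ell_2(\alpha)-\ell_1(\alpha)\ell_2(\beta)=0 .$$
The left side is a bilinear form in the rows of $L$, with matrix $\omega^j\beta\alpha^{\mathsf T}-\alpha\beta^{\mathsf T}$. This matrix is nonzero: if it vanished, then $\alpha$ and $\beta$ would be proportional, which would force $\omega^j=1$. At least half of all $2\times2$ matrices are invertible. So by Schwartz–Zippel the event has probability at most $4/q$ over $L\in\mathrm{GL}_2(\mathbb F)$.

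Let $a$ be any fixed nonzero form. A union bound over $j$, the roots $\alpha$ of $s$ and the roots $\beta$ of $a$ gives
$$\Pr_L[w_L\text{ and }a\text{ are not coprime}]\le\frac{4M\sigma\deg a}{q}.$$

Draw $L_1,\dots,L_t$ independently. At step $i$, apply this bound to $a=s\,w_{L_1}\cdots w_{L_{i-1}}$, whose degree is at most $tM\sigma\le D$. The total failure probability is at most $4tM\sigma D/q\le4D^2/q\le1/2$.

So with probability at least $1/2$, the forms $s,w_{L_1},\dots,w_{L_t}$ are pairwise coprime. In that event every $L_i$ is separating and Lemma 9 applies. Take expectations, and note that each $L_i$ is uniform. ∎

### 4.4 Proof of Theorem 5

Let $\eta(x)=x/(1+x)$. On $[0,\infty)$ this function is increasing and concave, with $\eta(0)=0$ and $\eta(x)\le\min\{1,x\}$. We first show that the piece $A_0$ satisfies
$$\mathop{\mathbb E}_{b\in\mathcal B}\eta\big(\rho_{A_0}(b)\big)\ge\frac1{96}.\tag{6}$$

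Let $\Phi$ be the normalized indicator of $A_0$ in $E_N$. It vanishes outside $F_0+E_N[s]$, and $\Phi(F_0+su)=q^{2\sigma}\phi(u)$.

Call $T$ *admissible* if $\det T$ is nonzero and coprime to $s$. At any fixed nonzero point of $\overline{\mathbb F}^{\,2}$, the value of $\det T$ is a nonzero quadratic polynomial in the coefficients of $T$. Apply Schwartz–Zippel at the roots of $s$ and at one more point. This shows that $T$ is admissible with probability at least $1-2(\sigma+1)/q\ge1/2$.

Fix a separating $L$ and an admissible $T$, and write
$$\rho(G)=\rho_{A_0}(L,T,G)=\mathop{\mathbb E}_{p\in E_e}\Phi(G+Tp^L).$$
The function $\rho$ is constant on each coset of the subspace $\{Tp^L:p\in E_e\}$, and equals the average of $\Phi$ there. Hence
$$
\mathop{\mathbb E}_G\eta(\rho(G))=\mathop{\mathbb E}_G\frac{\Phi(G)}{1+\rho(G)}=\mathop{\mathbb E}_{u\in A'}\frac1{1+\rho(F_0+su)}.\tag{7}
$$

We now compute $\rho(F_0+su)$. A vector $p\in E_e$ contributes only if $s$ divides $Tp^L$. In that case, multiplying by $\operatorname{adj}(T)$ shows that $s$ divides $(\det T)p^L$, and admissibility gives $s\mid p^L$. Since $p^L$ is invariant, every $s\circ\gamma^j$ divides $p^L$. These forms are pairwise coprime, so $sw_L\mid p^L$.

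The form $sw_L$ is invariant and has degree $M\sigma$. By (Inv), $sw_L=\bar s^{\,L}$ for some nonzero $\bar s\in P_\sigma$. The quotient $p^L/(sw_L)$ is also invariant, so by (Inv) again $p=\bar s\,p'$ with $p'\in E_{e'}$.

Vectors of this shape make up a $q^{-2\sigma}$ fraction of $E_e$. Each of them contributes $q^{2\sigma}\phi(u+w_LT(p')^L)$. Therefore
$$
\rho(F_0+su)=Y_{L,T}(u),\qquad\text{where}\quad Y_{L,T}(u):=\mathop{\mathbb E}_{p'\in E_{e'}}\phi\big(u+w_LT(p')^L\big).\tag{8}
$$

The quantity $Y_{L,T}(u)$ is defined and nonnegative for every $T$, and its average over all $T$ is $Z_L(u)$. By Cauchy–Schwarz,
$$
\mathop{\mathbb E}_T\frac{\mathbf 1[T\text{ is admissible}]}{1+Y_{L,T}(u)}\ \ge\ \frac{\Pr[T\text{ is admissible}]^2}{\mathbb E_T[1+Y_{L,T}(u)]}\ \ge\ \frac1{4(1+Z_L(u))}.
$$
Combine this with (7), (8) and Lemma 10. Since a uniform $L\in\mathbb F^{2\times 2}$ is invertible with probability at least $1/2$, the left side of (6) is at least $\frac12\cdot\frac14\cdot\frac1{12}$. This proves (6).

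Now let $A_1,A_2,\dots$ be the pieces of $A$ given by Lemma 6, and put $\lambda_i=|A_i|/|A|$. Then $\frac12\le\sum_i\lambda_i\le1$ and $\rho_A\ge\sum_i\lambda_i\rho_{A_i}$. By the properties of $\eta$, and (6) applied to each piece,
$$
\mathop{\mathbb E}_b\min\{1,\rho_A(b)\}\ \ge\ \sum_i\lambda_i\mathop{\mathbb E}_b\eta\big(\rho_{A_i}(b)\big)\ \ge\ \frac1{192}\ >\ \kappa .\qquad∎
$$

## 5. Proof of Theorem 2

Take $M=2$ and $f=\mathrm{TS}$, so that $t=\Theta(\sqrt n)$.

### The one-way quantum protocol

Alice sends four copies of $|\psi_F\rangle$. Bob measures $\Pi_b$ on each and accepts if all four tests pass. By Lemma 4, he accepts 1-inputs with certainty and 0-inputs with probability at most $1/4$.

### The classical lower bound

Let $\mu$ be the uniform distribution on $E_N\times\mathcal B$. Define a measure $\nu$ of total mass at most $1$ as follows. Choose $b$ uniformly. If $b$ is regular, choose $F$ uniformly in $V_b$; otherwise discard the sample. By Lemma 3, $\nu$ is supported on 1-inputs, and the 1-inputs have $\mu$-measure at most $1/q$. Moreover,
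$$\nu(A\times\{b\})=\rho_A(b)\,\mu(A\times\{b\}).$$

Given a randomized one-way protocol, reduce its error to $\kappa/40$ by a constant number of repetitions. Fixing the coins then gives a deterministic one-way protocol with messages of length $C=O(\mathsf R^\to(f))$ and
$$\mu(\text{accept})+\nu(\text{reject})\le\frac\kappa{20}+\frac1q\le\frac\kappa{10}.\tag{9}$$

Alice's messages partition $E_N$ into at most $2^C$ sets $A$. For each $A$ and $b$, Bob either accepts all of $A\times\{b\}$ or rejects all of it. So the left side of (9) is at least
$$\sum_A\mu(A)\mathop{\mathbb E}_b\min\{1,\rho_A(b)\}.$$
If $C\le t-2$, the sets of density less than $2^{1-t}$ have total density at most $1/2$. By Theorem 5 the sum is then at least $\kappa/2$, contradicting (9). Thus $\mathsf R^\to(f)=\Omega(t)=\Omega(\sqrt n)$.

### The simultaneous-message protocol

We adapt the protocol of [Gav26b]. If $b$ is not regular, Bob tells the referee to reject. Otherwise let $U$ be the involution defined by (1). Let $\chi$ be a nontrivial additive character of $\mathbb F$, and consider the orthonormal basis
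$$|z,\hat u\rangle=\frac1q\sum_{v\in\mathbb F^2}\chi(u\cdot v)|z,v\rangle\qquad(z,u\in\mathbb F^2).$$
In this basis all $q^4$ amplitudes of $|\psi_F\rangle$ have the same modulus. For each $z$, the map $U$ acts on the second register by an invertible affine map. So $U$ permutes this basis up to phases.

Label the basis vectors by distinct strings in $\{0,1\}^a$, where $q^4\le2^a<2q^4$. Extend $U$ by the identity on unused labels. Extend $|\psi_F\rangle$ to a state $|\psi'\rangle=2^{-a/2}\sum_x\alpha_x|x\rangle$ with all $|\alpha_x|=1$, by keeping the original phases and setting $\alpha_x=1$ on unused labels.

Measuring the observable $U$ on $|\psi'\rangle$ gives $-1$ with probability
$$\frac12\cdot\frac{q^4}{2^a}\big(1-\langle\psi_F|U|\psi_F\rangle\big).$$
This is $0$ on 1-inputs. By (2), it is at least $1/5$ on 0-inputs.

The players simulate this measurement with $a$ EPR pairs.

1. Alice applies $\operatorname{diag}(\alpha_x)$ to her share, measures in the Hadamard basis, and sends the outcome $y$. Bob now holds $S_y|\psi'\rangle$, where $S_y|x\rangle=(-1)^{x\cdot y}|x\rangle$.
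2. Bob measures which orbit $\{x,x'\}$ of the permutation underlying $U$ he is in; possibly $x=x'$. He then measures $U$, obtaining $\zeta\in\{\pm1\}$. He sends $\zeta$ and $\delta=x\oplus x'$.
3. The referee accepts if $\zeta\cdot(-1)^{y\cdot\delta}=1$.

The orbit measurement commutes with both $U$ and $S_y$. On the span of $|x\rangle$ and $|x'\rangle$ we have $S_yU=(-1)^{y\cdot\delta}US_y$. So $\zeta\cdot(-1)^{y\cdot\delta}$ is distributed exactly as the outcome of measuring $U$ on $|\psi'\rangle$.

Five independent repetitions give one-sided error at most $(4/5)^5<1/3$. They use $O(\log n)$ EPR pairs and $O(\log n)$ bits. ∎

## 6. Proof of Theorem 1

We give Bob many inputs to $\mathrm{TS}$ and ask whether at least one is accepted. To keep his input short, these inputs lie on a walk in an expander. We use two standard facts.

* **Explicit expanders** ([GG]; see [HLW, §8]). There is an absolute constant $\lambda<1$ such that, for every $m$, there is an 8-regular undirected multigraph on $\mathbb Z_m^2$ whose nontrivial normalized eigenvalues have absolute value at most $\lambda$. Neighbours can be computed in time polynomial in $\log m$.
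* **Expander Chernoff bound** [Hea]. Let $b_1,\dots,b_K$ be a random walk on such a graph from a uniform starting vertex. For every $[0,1]$-valued function $g$ on the vertices and every $\delta>0$,
$$\Pr\Big[\Big|\frac1K\sum_{i=1}^Kg(b_i)-\mathbb E\,g\Big|\ge\delta\Big]\le2\exp\big(-\delta^2(1-\lambda)K/4\big).$$

Since $|\mathcal B|=q^{8D+10}$ is a square, we can put such a graph on $\mathcal B$. Choose $K=\Theta(t)$ so that the bound above, with $\delta=\kappa/2$, is at most $2^{1-t}$.

Alice receives $F\in E_N$. Bob receives a starting vertex and $K-1$ edge labels, which specify a walk $y=(b_1,\dots,b_K)$. Define
$$f(F,y)=\bigvee_{i=1}^K\mathrm{TS}(F,b_i).$$
Bob's input takes at most $n/2+3K\le n$ bits. As in §2, we regard $f$ as a total function on $n$-bit strings. It is computable in polynomial time.

### The quantum protocol

Let $r$ be the least integer with $M^{-r/2}\le1/(16K)$, so that $r=O(\log n/\log M)$. Alice sends $\Psi=\psi_F^{\otimes r}$, which takes $O(\log^2n/\log M)$ qubits.

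Bob puts $\Gamma_i=\Pi_{b_i}^{\otimes r}$ and $S=\sum_i\Gamma_i$. Let $\Gamma$ be the spectral projector of $S$ for eigenvalues at least $1/4$. Bob measures $\{\Gamma,I-\Gamma\}$ and accepts on outcome $\Gamma$. This is a form of the quantum OR test of [HLM].

If $f(F,y)=0$, then $\Gamma\preceq4S$ and Lemma 4 give
$$\langle\Psi,\Gamma\Psi\rangle\le4KM^{-r/2}\le\frac14 .$$

If $f(F,y)=1$, then $\Gamma_i\Psi=\Psi$ for some $i$. Put $\Psi'=(I-\Gamma)\Psi$. Then
$$
\|\Psi'\|^2=\langle\Psi',\Psi\rangle=\langle\Gamma_i\Psi',\Psi\rangle\le\|\Gamma_i\Psi'\|\le\langle\Psi',S\Psi'\rangle^{1/2}\le\tfrac12\|\Psi'\| .
$$
So Bob rejects with probability $\|\Psi'\|^2\le1/4$.

### The classical lower bound

Now let $\mu$ be the uniform distribution on the inputs $(F,y)$. By Lemma 3, the 1-inputs have $\mu$-measure at most $K/q$.

Define $\nu$ as follows. Choose $y$ and $i\in\{1,\dots,K\}$ uniformly. If $b_i$ is regular, choose $F$ uniformly in $V_{b_i}$; otherwise discard the sample. This measure has mass at most $1$ and is supported on 1-inputs.

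We claim that every rectangle $A\times B$ satisfies
$$\nu(A\times B)\ \ge\ \frac\kappa2\Big(\mu(A\times B)-2^{1-t}\Big).\tag{10}$$
If $\mu(A)<2^{1-t}$, the right side is negative and there is nothing to prove. Otherwise, by the definition of $\nu$,
$$
\nu(A\times B)=\mu(A)\mathop{\mathbb E}_y\Big[\mathbf 1_B(y)\cdot\frac1K\sum_{i=1}^K\rho_A(b_i)\Big].
$$
By Theorem 5, the function $\min\{1,\rho_A\}$ has mean at least $\kappa$. By the choice of $K$, its average along the walk is at least $\kappa/2$ for all but a $2^{1-t}$ fraction of the $y$. Thus
$$\nu(A\times B)\ge\mu(A)\cdot\frac\kappa2\Big(\Pr[y\in B]-2^{1-t}\Big),$$
which implies (10).

Take any randomized interactive protocol for $f$. Reduce its error to $\kappa/40$, append the output to the transcript, and fix the coins. We obtain a deterministic protocol of cost $C=O(\mathsf R(f))$ with
$$\mu(\text{accept})+\nu(\text{reject})\le\frac\kappa{20}+\frac Kq\le\frac\kappa{10}.$$
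In particular, $\mu(\text{reject})\ge0.9$. The rejected inputs are a disjoint union of at most $2^C$ rectangles. Summing (10) over them gives
$$\frac\kappa{10}\ \ge\ \nu(\text{reject})\ \ge\ \frac\kappa2\big(0.9-2^{C+1-t}\big).$$
So $2^{C+1-t}\ge0.7$, and $C\ge t-2$. Therefore $\mathsf R(f)=\Omega(t)=\Omega(\sqrt n/M)$. ∎

## 7. What remains open

We do not know whether one quantum message of polylogarithmic length can replace $n^{1-\varepsilon}$ classical bits for a total function, as several messages can [LG]. Our simultaneous-message protocol uses a logarithmic amount of entanglement. For quantum simultaneous messages without entanglement, we do not improve the quadratic separation of [Gav26b].
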